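\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\M}{\mathbb M}
\newcommand{\g}{\mathfrak g}
\newcommand{\q}{\mathfrak q}
\newcommand{\F}{\mathcal F}
\newcommand{\tF}{\widetilde{\mathcal F}}
\newcommand{\la}{\lambda}
\newcommand{\hf}{\tfrac12}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\Cl}{\mathrm{Cl}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}

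\begin{document}

\title[Finite-dimensional $\q(n)$-modules and arc superalgebras]{Finite-dimensional modules over queer Lie superalgebras and arc superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe every block of finite-dimensional modules over the queer Lie superalgebra $\q(n)$, for all $n$ and all weights, by an explicit arc superalgebra. The even subalgebra need not act semisimply. It follows that the half-integer weight modules form a Serre quotient of the category of integer weight modules, which lifts a theorem of Cheng and Kwon from Grothendieck groups to categories. We also determine the extension quiver of the category of modules that are semisimple over the even subalgebra.
\end{abstract}

\subjclass[2020]{17B10, 20C08}
\maketitle

\section{Introduction}

The characters of the finite-dimensional irreducible modules $L(\la)$ over the queer Lie superalgebra $\q(n)$ are known. Penkov and Serganova \cite{PS} found an algorithm for them, and Brundan \cite{Br} expressed the integer weight case through a canonical basis of type $B_\infty$ (see also \cite{SZ,Sv3}). Cheng and Kwon showed that the integer case contains the half-integer one. For a half-integer weight $\la$, let $\la^\sharp$ be obtained by moving each entry away from zero by $\hf$. Their main theorem \cite[Theorem 6.4]{CK} realizes the half-integer Grothendieck group as a quotient of the integer one, with $[L(\la^\sharp)]$ going to $[L(\la)]$. They suggested that the categories themselves should be related \cite[Remark 6.5]{CK}.

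Less is known about these categories. The existing results concern the category $\F$ of finite-dimensional modules that are semisimple over $\q(n)_{\bar0}$. Brundan and Davidson \cite{BD2} identified its half-integer blocks with module categories over generalized Khovanov arc algebras. The integer blocks are not highest weight categories in general. Serganova \cite{Se} reduced their study to a list of standard cases, and they were described by Mazorchuk and Miemietz \cite{MM} for $n=2$ and by Grantcharov and Serganova \cite{GS} for $n=3$. For general $n$, self-extensions of irreducible modules were found in \cite{GS}. Gorelik \cite{Go} gave a necessary condition for two distinct irreducible modules to have an extension, which is sufficient in most cases but not in all. To our knowledge the integer blocks have not been described for general $n$.

In this paper we describe all blocks of the category $\tF$ of \emph{all} finite-dimensional $\q(n)$-modules. We define superalgebras $\K_r^0$ and $\K_r^1$ over $\C[[\hbar]]$, with explicit bases and products. Their diagrams are cup diagrams in which some strands end on a wall and carry Clifford generators. Up to a Clifford factor, each integer block of $\tF$ is the category of finite-dimensional modules over one of these superalgebras, and each half-integer block is obtained by omitting the diagrams that meet the wall (Theorem \ref{thm:main}). Setting $\hbar=0$ gives the blocks of $\F$; for half-integer weights this is a form of the theorem of \cite{BD2}. As a first application we obtain the categorical version of the Cheng--Kwon theorem (Corollary \ref{cor:quot}). As a second we compute $\Ext^1_\F$ between any two irreducible modules (Theorem \ref{thm:ext}). Our results do not address the irreducible characters in the full BGG category.

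Like Brundan and Stroppel \cite{BS3,BS4} for $\mathfrak{gl}(m|n)$, we tensor a typical module with the natural module and compare a Hecke algebra of level two with Khovanov's tangle calculus \cite{Kh}. We make the comparison after shifting all weights by $\hbar$, which makes both sides generically semisimple. On the side of tangles this is Lee's deformation \cite{Le}. On the Hecke side it is the method of seminormal forms, used for quiver Hecke algebras in \cite{HM,EM} and available for Sergeev algebras by \cite{Na,HKS,SW}. Our normalization of the generators is modelled on \cite{KKT}. The diagrams encode the combinatorics of \cite{Br}, and similar ones appear in \cite{GoS}. The character formulas of \cite{Br,CK} are used only to label the irreducible modules.

The paper is arranged as follows. Section 2 collects background, and Section 3 defines the arc superalgebras. In Section 4 we construct an algebra of matrices from tangles, and in Section 5 we identify it with an algebra of $\q(n)$-endomorphisms. The main theorem is proved in Section 6, and the applications are given in Section 7.

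\medskip
\noindent{\bf Notation.} We write $\N$ for the positive integers and $\Cl_k$ for the complex Clifford superalgebra on $k$ odd generators. Modules are supermodules, and $\Hom$ and $\Ext$ include both parities. Irreducible and projective modules are named up to parity shift. We put $R=\C[[\hbar]]$, let $\Bbbk$ be an algebraic closure of $\C((\hbar))$, and fix $t_+,t_-\in\Bbbk$ with $t_\pm^2=\pm\hbar$.

\section{Preliminaries}

Let $V=\C^{n|n}$ and let $c$ be an odd involution of $V$. Then $\g=\q(n)$ is the supercommutant of $c$ in $\End V$. We have $\g_{\bar0}=\mathfrak{gl}(n)$, with diagonal matrix units $h_1,\dots,h_n$. The irreducible module $L(\la)$ of highest weight $\la=(\la_1,\dots,\la_n)$ is finite dimensional exactly when $\la$ is \emph{dominant}: for each $j$, either $\la_j-\la_{j+1}\in\N$ or $\la_j=\la_{j+1}=0$ \cite{Pe}. Let $z(\la)$ be the number of zero entries. Then $\End_\g L(\la)$ is $\C$ if $n-z(\la)$ is even, and $\Cl_1$ otherwise. Put
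\[
\mathsf e_\mu=\prod_{\alpha>0}\frac{1+e^{-\alpha}}{1-e^{-\alpha}}\sum_{w\in S_n}\sgn(w)e^{w\mu},
\]
where $\alpha$ runs over the positive roots of $\mathfrak{gl}(n)$. A dominant $\la$ is \emph{strongly typical} if $\la_i+\la_j\ne0$ for all $i\le j$. In that case $L(\la)$ is projective in $\F$ and $\ch L(\la)=2^{\lceil n/2\rceil}\mathsf e_\la$ (see \cite{Pe} and \cite[Chapter 2]{CW}). These facts hold equally over $\Bbbk$.

A dominant weight with entries outside $\hf\Z$ is strongly typical. Until Section 6 we consider weights with entries in $\zeta+\Z$, where $\zeta=0$ or $\hf$. A \emph{position} is a positive element $p$ of $\zeta+\Z$. Given a dominant $\la$, label $p$ by $>$ if $p$ is an entry of $\la$ and $-p$ is not, and by $<$ in the opposite case. An unlabelled position is \emph{free}. It is \emph{full} if both $\pm p$ are entries, and \emph{empty} otherwise. The labelled positions with their labels form the \emph{core} $\Theta$ of $\la$. Two such weights have the same central character exactly when their cores agree \cite{Sv1}. Let $\tF_\Theta$ and $\F_\Theta$ be the corresponding summands of $\tF$ and $\F$. We write
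\begin{equation}\label{eq:type}
n=|\Theta|+2r+\epsilon,\qquad \epsilon\in\{0,1\}.
\end{equation}
If $\zeta=\hf$, then $\epsilon=0$.

\begin{lem}\label{lem:frob}
Let $u:P\to P'$ be a non-zero map in $\F$ with $P$ projective. Then $gu\neq0$ for some $g:P'\to P$.
\end{lem}

\begin{proof}
Since $\Lambda^{\rm top}\g_{\bar1}$ is a trivial $\g_{\bar0}$-module, induction and coinduction from $\g_{\bar0}$ agree up to parity. Hence projectives are injective. Comparing multiplicities in induced modules shows that the head and the socle of an indecomposable projective have proportional characters, so they agree up to parity. An irreducible quotient of $u(P)$ therefore embeds in $P$. Extend the resulting map $u(P)\to P$ to $P'$.
\end{proof}

Let $\F_R$ be the category of $\g\otimes R$-modules that are finitely generated over $R$ and on which the operators $h_i-\hbar$ are diagonalizable with eigenvalues in $\C$. On a finite-dimensional $\g$-module, let $\hbar$ act as the nilpotent part of the central element $\frac1n\sum h_i$. This identifies $\tF$ with the finite-dimensional objects of $\F_R$, and $\F$ with the objects killed by $\hbar$.

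Let $\g_{\bar0}$ act on $R$ by $\hbar\cdot{\rm tr}$. For an irreducible finite-dimensional $\g_{\bar0}$-module $E$, the module ${\rm Ind}_{\g_{\bar0}}^{\g}(E\otimes R)$ is projective in $\F_R$ and free over $R$. By lifting idempotents, $L(\la)$ has an $R$-free projective cover $\widehat P(\la)$ in $\F_R$, which reduces modulo $\hbar$ to its projective cover in $\F$. Homomorphism spaces between such projectives are $R$-free and commute with reduction.

For a strictly decreasing $\mu$, the weight $\mu+\hbar=(\mu_j+\hbar)_j$ is strongly typical over $\Bbbk$. The module $L(\mu+\hbar)$ has a lattice over $\C[[\hbar^{1/2}]]$ whose reduction has character $2^{\lceil n/2\rceil}\mathsf e_\mu$. Applying $\Hom(\widehat P(\la),-)$ to this lattice gives
\begin{equation}\label{eq:brauer}
L(\mu+\hbar)\text{ occurs in }\widehat P(\la)\otimes_R\Bbbk
\iff \ch L(\la)\text{ occurs in }\mathsf e_\mu .
\end{equation}

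\section{Arc superalgebras}

For $z\ge0$ take anticommuting odd generators $\gamma_1,\dots,\gamma_z$, together with $\gamma_0$ if $z$ is odd, subject to $\gamma_j^2=(-1)^j$. Let $\Sigma_z$ be an irreducible module over this Clifford superalgebra. For $z\equiv z'\pmod 2$, let $S(z,z')$ be the space of linear maps $\Sigma_{z'}\to\Sigma_z$ that supercommute with $\gamma_0$ when it is present. It has dimension $2^{(z+z')/2}$, and $S(z,z)$ is the Clifford algebra on $\gamma_1,\dots,\gamma_z$. The operators
\[
\Gamma_jv=\gamma_jv\quad(1\le j\le z),\qquad
\Gamma_{z+z'+1-j}\,v=(-1)^{|v|}v\gamma_j\quad(1\le j\le z')
\]
anticommute and satisfy $\Gamma_j^2=(-1)^j$. Thus $S(z,z')$ is their spinor module.

Let $\pi$ be a non-crossing perfect matching of $\{1,\dots,z+z'\}$. Each pair joins an odd and an even number, so the $\Gamma_j-\Gamma_k$ with $\{j,k\}\in\pi$ span a maximal isotropic subspace. Their common kernel is spanned by a homogeneous vector $\omega_\pi$. Let $\Lambda_\pi\subset\Bbbk\otimes S(z,z')$ be the smallest $R$-submodule that contains $\omega_\pi$ and is stable under all $t_+\Gamma_j$. It has the basis
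\begin{equation}\label{eq:spinbasis}
\prod_{\{j<k\}\in J}(t_+\Gamma_j)\,\omega_\pi\qquad(J\subseteq\pi).
\end{equation}

\begin{lem}\label{lem:spin}
If two non-crossing matchings $\pi,\pi'$ differ in exactly two pairs, then $t_+\Lambda_\pi\subseteq\Lambda_{\pi'}$.
\end{lem}

\begin{proof}
Say $\{i,j\},\{k,l\}\in\pi$ and $\{i,l\},\{k,j\}\in\pi'$. The vector $(\Gamma_i-\Gamma_j)\omega_{\pi'}$ is non-zero. It is killed by $\Gamma_i-\Gamma_j$, by $\Gamma_i-\Gamma_j+\Gamma_k-\Gamma_l$, and by the differences for the common pairs. So it is a multiple of $\omega_\pi$, and $t_+\omega_\pi\in\Lambda_{\pi'}$.
\end{proof}

Place the points $1,2,\dots$ on a horizontal line, with a vertical \emph{wall} to their left. A \emph{cup diagram} $a$ of type $(r,\epsilon)$ has $r-k$ non-crossing cups below the line, for some $0\le k\le r$, and no cup encloses an unmatched point. The first $z(a)=2k+\epsilon$ unmatched points are joined to the wall by non-crossing \emph{wall strands}. The other unmatched points carry downward \emph{rays}. Ends on the wall are always numbered from bottom to top.

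A \emph{colouring} of a diagram gives each component a sign. We require that components meeting the wall have colour $+$, and that the component of the $j$th ray from the left has colour $(-1)^j$. A \emph{state} is an $r$-element subset $\mu\subset\N$. Put
\begin{equation}\label{eq:colour}
\chi_\mu(k)=(-1)^{k+\epsilon}\quad(k\notin\mu),\qquad \chi_\mu(k)=-(-1)^{k+\epsilon}\quad(k\in\mu).
\end{equation}
We call $\mu$ \emph{compatible} with $a$ if $\chi_\mu$ defines a colouring of $a$. Each colouring comes from a unique state. That state contains one end of each cup, the ends of $\lfloor z(a)/2\rfloor$ wall strands, and no end of a ray. The set of compatible states determines $a$.

Let $a\bar b$ be obtained by placing the mirror image of $b$ on top of $a$, with upper and lower rays numbered separately. Its colourings correspond to the states compatible with both $a$ and $b$.

\begin{lem}\label{lem:lines}
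If $a\bar b$ has a colouring, then each component is a circle, a \emph{wall line} with both ends on the wall, or a \emph{ray line} joining the $j$th lower ray to the $j$th upper ray.
\end{lem}

\begin{proof}
If two lower rays were joined, an even number of rays would lie between them, and their colours would differ. If a lower ray were joined to the wall, then by planarity the first lower ray would be too, but its colour is $-$. The same holds for upper rays.
\end{proof}

The wall lines thus define a matching $\pi(a,b)$. Let $\K(a,b)$ be the $R$-module spanned by the following functions of a colouring $\chi$ of $a\bar b$, with values in $\Bbbk\otimes S(z(a),z(b))$:
\begin{equation}\label{eq:K}
\prod_{\text{cups $u$ of $b$}}t_{\chi(u)}\prod_{\text{circles $C$ of $a\bar b$}}t_{\chi(C)}^{\pm1}\cdot v,\qquad v\in\Lambda_{\pi(a,b)}.
\end{equation}
The exponents are chosen independently, and letting $v$ run over \eqref{eq:spinbasis} gives a basis. If there is no colouring, then $\K(a,b)=0$. Regard these as functions on all states, extended by zero, and define the product of $u\in\K(a,b)$ and $u'\in\K(b,b')$ by
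\[
(uu')(\mu)=u(\mu)\circ u'(\mu).
\]
It is part of Theorem \ref{thm:main} that $uu'\in\K(a,b')$. The \emph{arc superalgebra} $\K_r^\epsilon$ is the direct sum of all $\K(a,b)$ of type $(r,\epsilon)$. We write $\K_r^\times\subseteq\K_r^0$ for the sum over diagrams without wall strands.

Let $g_{ab}$ be the function \eqref{eq:K} with all exponents $-1$ and $v=\omega_{\pi(a,b)}$. We may take $g_{aa}$ to be the identity $1_a$ of $\K(a,a)$. This is a local algebra, generated by a \emph{dot} $\chi(u)\hbar$ for each cup $u$ and by the odd elements $y_j=t_+\gamma_j$.

Now fix a core $\Theta$, define $(r,\epsilon)$ by \eqref{eq:type}, and number the free positions by $\N$. The strictly decreasing weights with core $\Theta$ correspond to states, by taking the full positions. For a dominant $\la$ with core $\Theta$, go through the full positions from right to left, and join each by a cup to the nearest unused empty position on its right. This gives a cup diagram $\underline\la$ with $z(\underline\la)=z(\la)$. The map $\la\mapsto\underline\la$ is a bijection onto the diagrams of type $(r,\epsilon)$ if $\zeta=0$, and onto those without wall strands if $\zeta=\hf$. In this language, \cite[Main Theorem]{Br} and \cite[Theorem 5.3]{CK} give the following.

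\begin{prop}\label{prop:char}
Let $\mu$ be strictly decreasing and $\la$ dominant. Then $\ch L(\la)$ occurs in $\mathsf e_\mu$ if and only if $\la$ and $\mu$ have the same core and $\mu$ is compatible with $\underline\la$.
\end{prop}

\section{Paths and tangles}

Fix a position $m$ and put $\la^0=(-m,-m-1,\dots,-m-n+1)$. A \emph{path} is a sequence $T=(\mu^0,\dots,\mu^d)$ of strictly decreasing weights with $\mu^0=\la^0$, in which each step raises one entry by $1$. If step $k$ raises the $j$th entry from $\kappa_k-\hf$ to $\kappa_k+\hf$, we call $(j,\kappa_k)$ its \emph{box} and $i_k=|\kappa_k|$ its \emph{residue}. Paths ending at $\mu$ are the standard tableaux of shape $\mu-\la^0$. Steps $k$ and $k+1$ can be interchanged, giving a path $s_kT$, exactly when $|\kappa_k-\kappa_{k+1}|\ge2$. Any two paths with the same end point are connected by such interchanges.

Write $\bullet$ for a free position. A step of residue $i>\hf$ changes the positions $(i-\hf,i+\hf)$ in one of four ways:
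\begin{equation}\label{eq:moves}
(>,\bullet)\to(\bullet,>),\quad(\bullet,<)\to(<,\bullet),\quad(>,<)\to(\bullet,\bullet),\quad(\bullet,\bullet)\to(<,>).
\end{equation}
A step of residue $\hf$ is a \emph{wall step}. It changes position $1$ from $<$ to $\bullet$, or from $\bullet$ to $>$. A step of residue $0$ changes position $\hf$ from $<$ to $>$. So the residue sequence $\bi=(i_1,\dots,i_d)$ determines the cores of all the $\mu^k$.

Draw these cores on horizontal lines, from bottom to top, and join the free positions not involved in a step vertically. In the four cases of \eqref{eq:moves}, join the two symbols $\bullet$ by a segment, a segment, a cup and a cap. At a wall step, join $\bullet$ to the wall. Finally, attach rays to the free positions of $\la^0$. Call the resulting tangle $D(\bi)$.

For a free position $p$ of a strictly decreasing $\mu$, formula \eqref{eq:colour} reads
\begin{equation}\label{eq:colour2}
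\chi_\mu(p)=(-1)^{\lceil p\rceil+\#\{j\,:\,-p\le\mu_j<p\}}.
\end{equation}

\begin{lem}\label{lem:paths}
Formula \eqref{eq:colour2} gives a bijection from the paths with residue sequence $\bi$ to the colourings of $D(\bi)$. If $i_k\neq0$, then $\sgn\kappa_k$ is the colour of the strand drawn at step $k$, times a sign that depends only on $\bi$ and $k$. At the $j$th wall step, $\sgn\kappa_k=(-1)^j$. Moreover, let $B,B'$ be the boxes at steps $k,k+1$ of such a path $T$.
\begin{itemize}
\item[(a)] If $|i_k-i_{k+1}|\ge2$, the steps can be interchanged, and this changes the coloured tangle by an isotopy.
\item[(b)] Suppose $|i_k-i_{k+1}|=1$ and the steps can be interchanged in some path with residue sequence $\bi$. Then $D(s_k\bi)$ comes from $D(\bi)$ by a saddle move on the two strands drawn at these steps. The steps of $T$ can be interchanged exactly when these strands have the same colour $\chi$. In that case $s_kT$ is the induced colouring, and $\chi$ depends only on $\{B,B'\}$.
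\item[(c)] If $i_k=i_{k+1}>\hf$, the two steps draw a \emph{small circle}. Its colour depends only on $(B,B')$, and interchanging the steps reverses it.
\item[(d)] If $i_k=i_{k+1}=\hf$, the two steps draw a \emph{small wall arc} and cannot be interchanged.
\end{itemize}
The case $i_k=i_{k+1}=0$ does not occur.
\end{lem}

\begin{proof}
Along a segment, a position stays full or stays empty. A cup or cap has one full and one empty end, and either choice is possible. In each case the choice decides whether a positive or a negative entry moves. Position $1$ has colour $+$ exactly when just one of $-1,0$ is an entry. This holds after a wall step from $<$ to $\bullet$, and it is the condition for a wall step from $\bullet$ to $>$ to be possible. The moves $-1\to0$ and $0\to1$ must alternate. Together with \eqref{eq:colour2}, this proves the first three assertions. Part (a) is clear, and the shapes in (c) and (d) are forced by the list of moves.

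In (b), let $p$ be the position common to the two steps. They can be interchanged exactly when $\kappa_k\kappa_{k+1}<0$, that is, when both of $\pm p$ are entered or both are left. Then $p$ is free before and after the two steps, a property that depends only on $\bi$. The first step joins the lower copy of $p$ to a point on one side of $p$, and the second joins the upper copy to a point on the other side. Reversing the order exchanges the sides, which is a saddle move. The count in \eqref{eq:colour2} is unchanged by the two steps if $\kappa_k\kappa_{k+1}<0$, and changes by one otherwise. This gives the criterion on colours.

Finally, if the $j$th entry moves to or from $p$, then this box determines the number of entries $\ge p$. The same holds for $-p$. So the boxes determine the colour in (b), and also in (c) with $p=i_k-\hf$.
\end{proof}

From now on we only consider paths whose end point has a fixed core $\Theta$. They have a common length $d$ and a common number $\ell$ of wall steps, and $\ell\equiv\epsilon\pmod2$. Let
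\[
\M=\bigoplus_{T,T'}\Bbbk E_{TT'}\otimes S(\ell,\ell),
\]
where the $E_{TT'}$ are even matrix units indexed by pairs of paths with the same end point. In the next definition, sums run over paths $T$ with residue sequence $\bi$, and $e(\bi)=\sum E_{TT}$. Let $A\subset\M$ be the $R$-algebra generated by the following elements, for all $\bi$.
\begin{itemize}
\item[(E1)] The idempotent $e(\bi)$, the dots $X_ke(\bi)=\sum\sgn(\kappa_k)\hbar E_{TT}$ for $i_k\ne0$, and $y_j=t_+\gamma_j$ for $1\le j\le\ell$.
\item[(E2)] In case (a) of Lemma \ref{lem:paths}, the element $\sum E_{s_kT,T}$.
\item[(E3)] In case (b), the element $\sum t_\chi E_{s_kT,T}$, summed over the $T$ for which $s_kT$ exists.
\item[(E4)] In case (c), the element $\partial=\sum_T\sum_{T'\in\{T,s_kT\}}t_{\chi(T')}^{-1}t_{\chi(T)}^{-1}E_{T'T}$, where $\chi(T)$ is the colour of the small circle.
\item[(E5)] In case (d), the element $\eta=\hbar^{-1}(y_j-y_{j+1})e(\bi)$, where the two steps are the wall steps numbered $j$ and $j+1$.
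\end{itemize}

Let $D(\bi,\bj)$ be obtained by placing the mirror image of $D(\bj)$ on top of $D(\bi)$. Its colourings are the pairs $(T,T')$ of paths with residue sequences $\bi,\bj$ and a common end point $\mu$. Lemma \ref{lem:lines} applies with the same proof, so if there is a colouring, the wall lines define a matching $\pi$ of $2\ell$ points. Let $M(\bi,\bj)\subset e(\bi)\M e(\bj)$ be the $R$-span of the elements
\begin{equation}\label{eq:M}
\sum_{(T,T')}t_+^{-\lfloor\ell/2\rfloor}\prod_{p\text{ full in }\mu}t_{\chi_\mu(p)}\prod_{\text{circles }C}t_{\chi(C)}^{\pm1}\cdot E_{TT'}\otimes v,\qquad v\in\Lambda_\pi.
\end{equation}
It is free over $R$ of rank $\dim_\Bbbk e(\bi)\M e(\bj)$.

\begin{prop}\label{prop:module}
The sum $\bigoplus_\bi M(\bi,\bj)$ is stable under left multiplication by $A$.
\end{prop}

\begin{proof}
The generators do not change $\mu$, so the first two factors of \eqref{eq:M} play no role. For any component $C$, multiplication by $\chi(C)\hbar=t_{\chi(C)}^2$ preserves $M(\bi,\bj)$. This settles (E1), and (E2) is clear.

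The element $\partial$ acts only on the factor for its small circle. It sends $t_\chi^{-1}$ to $0$ and $t_\chi$ to $2t_\chi^{-1}$. For (E5) we have $\{j,j+1\}\in\pi$. So $\eta$ kills $\omega_\pi$, anticommutes with the $\Gamma$'s of the other pairs, and satisfies $\eta y_j+y_j\eta=2(-1)^j$. Thus it preserves $\Lambda_\pi$.

For (E3) we may assume that the diagrams before and after the saddle both have colourings. By Lemma \ref{lem:lines} and planarity there are three cases.

If a circle merges into another component, its factor $t_\chi^{\pm1}$ is multiplied by $t_\chi$ and becomes $\chi\hbar$ or $1$.

If a new circle of colour $\chi'$ splits from a component of colour $\chi$, we multiply by
\[
t_\chi\delta_{\chi\chi'}=\hf\,t_{\chi'}^{-1}(\chi\hbar+\chi'\hbar).
\]

If two wall lines are reconnected, we multiply by $t_+$ and apply Lemma \ref{lem:spin}. In each case the result lies in $M(s_k\bi,\bj)$.
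\end{proof}

\begin{lem}\label{lem:special}
Let $a=\underline\la$, where $\la$ has core $\Theta$. For all large $m$ there is a residue sequence $\bi_a$ such that $D(\bi_a)$ is isotopic to $a$ together with some small circles and small wall arcs.
\end{lem}

\begin{proof}
Draw $a$ on the free positions of $\Theta$ and apply the moves backwards. A label $>$ can move left past a free position, and also past a label $<$ at the cost of a small circle. At the first position it can be changed to $<$, at the cost of a small wall arc when $\zeta=0$. A label $<$ can move right past a free position. So we can turn all labels into $<$ and move them to the right of all cups and wall strands.

If a cup remains, then some cup has adjacent ends. Replace it by $(>,<)$ and repeat. If no cup but some wall strand remains, then one ends at position $1$. Replace it by $<$ and repeat. We end with rays and $n$ labels $<$, and we move the labels to $m,\dots,m+n-1$. The tangle so obtained has a colouring, and so it comes from a path.
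\end{proof}

\begin{prop}\label{prop:reduce}
Choose sequences $\bi_a$ as in Lemma \ref{lem:special} for finitely many diagrams $a$ and a common $m$.
\begin{itemize}
\item[(1)] We have $e(\bi_a)\in M(\bi_a,\bi_a)\subseteq A$.
\item[(2)] There are even idempotents $e_a\in M(\bi_a,\bi_a)$ and identifications $e_aM(\bi_a,\bi_b)e_b=\K(a,b)$, compatible with products, up to shifting the parity of some $\Sigma_{z(a)}$. The component of $e_a$ at an end point $\mu$ is non-zero exactly when $\mu$ is compatible with $a$.
\end{itemize}
\end{prop}

\begin{proof}
For any $b$, the small wall arcs of $D(\bi_b)$ number $(\ell-z(b))/2$. So for $\mu$ compatible with $b$, the first two factors of \eqref{eq:M} have product
\begin{equation}\label{eq:factor}
t_+^{-(\ell-z(b))/2}\prod_{\text{cups $u$ of $b$}}t_{\chi(u)}.
\end{equation}

(1) In $D(\bi_a,\bi_a)$ each cup of $a$ lies on its own circle. The vector $\omega_\pi$ is proportional to the product of the $\gamma_j-\gamma_{j+1}$ over the small wall arcs of $D(\bi_a)$. By \eqref{eq:factor}, the element \eqref{eq:M} with all exponents $-1$ and $v=\omega_\pi$ is therefore proportional to the product of the elements $\partial$ and $\eta$ for all small circles and small wall arcs. The other basis elements are obtained from it by left and right multiplication by dots and by the $y_j$. This gives $M(\bi_a,\bi_a)\subseteq A$. Write $X=\chi\hbar$ for the dot on a small circle. The identities $X\partial+\partial X=2$ and $y_j\eta+\eta y_j=2(-1)^j$ show that $e(\bi_a)\in M(\bi_a,\bi_a)$.

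(2) Let $e_a$ be the product of the commuting idempotents $\hf\partial X$ and $\hf(-1)^j\eta y_j$, over all small circles and small wall arcs. Let the component of $\M$ at $\mu$ act on $\bigoplus_T\Bbbk\otimes\Sigma_\ell$. If $\mu$ is not compatible with $a$, then $e_a$ acts as zero. Otherwise its image is the tensor product of the lines spanned by $(t_\chi^{-1})_\chi$, one for each small circle, with the common kernel of the elements $\eta$. The remaining $\gamma_j$ make this kernel a copy of $\Sigma_{z(a)}$, up to parity. We use these identifications, which do not depend on $\mu$.

The module $e_aM(\bi_a,\bi_b)e_b$ is spanned by the basis elements that have
\begin{itemize}
\item exponent $-1$ on the small circles of $D(\bi_a)$ and exponent $+1$ on those of $D(\bi_b)$;
\item no factor $t_+\Gamma_j$ on the small wall arcs of $D(\bi_a)$, and such a factor on each small wall arc of $D(\bi_b)$.
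\end{itemize}
Since $\sum_\chi t_\chi t_\chi^{-1}=2$, the small circles contribute only constants. The small wall arcs of $D(\bi_b)$ cancel the power of $t_+$ in \eqref{eq:factor}. The vector obtained from $\omega_\pi$ is non-zero and is killed by the differences $\Gamma_j-\Gamma_k$ for the other wall lines. Hence it is a multiple of $\omega_{\pi(a,b)}$. What remains is exactly \eqref{eq:K}.
\end{proof}

\section{The affine Sergeev algebra}

Put $P^0=\widehat P(\la^0)$ and $N=P^0\otimes V^{\otimes d}$. Since $\la^0$ is strongly typical, $P^0/\hbar P^0=L(\la^0)$. So $\End P^0$ is $R$ for even $n$ and $R\otimes\Cl_1$ for odd $n$.

Define the $\g$-equivariant projection $\pr:\End V\to\g$ by $\pr(u)=\hf(u+(-1)^{|u|}cuc)$. Let $\Omega\in\g\otimes\End V$ be the image of the signed flip under $2\pr\otimes1$. On $N$, let $s_k$ be the signed flip of the copies $k$ and $k+1$ of $V$, and let $c_k$ be $c$ acting on the $k$th copy. Put $x_k=\sum_{0\le j<k}\Omega_{jk}$, where the factor $0$ is $P^0$. These are $\g$-endomorphisms satisfying the relations of the affine Sergeev algebra \cite[Theorem 7.4.1]{HKS}. In particular, the $x_k$ commute with one another, and
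\[
x_kc_j=(-1)^{\delta_{jk}}c_jx_k,\qquad s_kx_k=x_{k+1}s_k-1-c_kc_{k+1}.
\]
Let $H\subseteq\End N$ be the $R$-algebra that they generate.

\begin{prop}\label{prop:fft}
We have $\End N=\End P^0\otimes_RH$.
\end{prop}

\begin{proof}
The two algebras supercommute, and $\Cl_1$ is a central simple superalgebra. So it suffices to show that they generate $\End N$. By Nakayama's lemma we may do this modulo $\hbar$. Put $L=L(\la^0)$.

By the density theorem, $\End_\C L$ is the product of $\End_\g L$ with the image of $U(\g)$. As a $\g$-module it is projective in $\F$, so surjections onto it split. It is therefore enough to consider the images of $\g$-invariants under the maps
\[
\theta_k:(\End V)^{\otimes k}\otimes\End V^{\otimes d}\longrightarrow U(\g)\otimes\End V^{\otimes d}
\]
that send $u_1\otimes\dots\otimes u_k\otimes u$ to $\pr(u_1)\cdots\pr(u_k)\otimes u$.

By Sergeev duality \cite{Sv2}, the invariants are spanned by permutations of the $k+d$ factors multiplied by copies of $c$. Interchanging two adjacent factors among the first $k$ changes the image by the image of an invariant under $\theta_{k-1}$. By induction on $k$, we may thus arrange the first $k$ factors in the order in which they occur along the cycles of the permutation. The image is then a multiple of a product of operators $s_j$, $c_j$, $\Omega_{0j}$ and invariants of $U(\g)$. The latter come from the cycles inside the first $k$ factors, and they act on $L$ by $\g$-endomorphisms. Finally, $\Omega_{0j}\in H$, because $\Omega_{ij}$ lies in the algebra generated by the flips and the $c$'s for $i>0$.
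\end{proof}

Let $\mu$ be strictly decreasing. By the character formula, $L(\mu+\hbar)\otimes V$ is the direct sum of two copies of $L(\nu+\hbar)$ for each strictly decreasing $\nu$ obtained by raising one entry $\mu_j$ by $1$. On these copies $\Omega^2$ acts as $(\mu_j+\hbar)(\mu_j+\hbar+1)$ \cite[Lemma 3.2]{BD1}. Hence $N\otimes_R\Bbbk$ is a direct sum of non-zero subspaces indexed by the paths $T$ of length $d$, and on the subspace for $T$ we have
\[
x_k^2=(\kappa_k+\hbar)^2-\tfrac14 .
\]
These eigenvalues determine $T$, so the projection $E_T$ lies in $H_\Bbbk=H\otimes_R\Bbbk$. The sum $e(\bi)$ of the $E_T$ with residue sequence $\bi$ is a primitive idempotent of $R[x_1^2,\dots,x_d^2]$, so it lies in $H$. We now replace $N$ and $H$ by their summands for the paths ending at the core $\Theta$.

Let $\mathcal P\subseteq H$ be generated by the $e(\bi)$, $x_k$ and $c_k$. It is complete, so it contains the following elements, defined on each $e(\bi)$. If $i_k\neq0$, put $X_k=\sqrt{x_k^2+1/4}-i_k$, taking the branch that acts on $E_T$ as $\sgn(\kappa_k)\hbar$. If $i_k=0$, put $X_k=\hbar$. If $k$ is the $j$th wall step, then $x_k^2=X_k(1+X_k)$, and we put
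\[
c_{(j)}=c_k,\qquad y_j=\sqrt{-1}\,c_kx_k(1+X_k)^{-1/2}.
\]
These $2\ell$ odd elements anticommute, and $y_j^2=(-1)^j\hbar$.

For each $i\ne\hf$ fix a branch of the invertible power series $\varphi_i(X)=\sqrt{(i+X)^2-1/4}$. If $k$ is not a wall step, then $x_k\varphi_{i_k}(X_k)^{-1}$ is an involution that anticommutes with $c_k$. Let $f\in\mathcal P$ be the projection onto the common fixed space of these involutions. Its conjugates by products of these $c_k$ sum to $1$. The algebra $f\mathcal Pf$ is generated by the $e(\bi)$, $X_k$, $c_{(j)}$ and $y_j$, multiplied by $f$.

Nazarov's intertwiners \cite{Na} (see also \cite[\S14.8]{Kl}) may be written in $H_\Bbbk$ as
\begin{equation}\label{eq:Psi}
\Psi_k=s_k+(x_k-x_{k+1})^{-1}+c_kc_{k+1}(x_k+x_{k+1})^{-1}.
\end{equation}
They satisfy the braid relations. Moving $\Psi_k$ past $x_j$ or $c_j$ applies the transposition $(k,k+1)$ to the index $j$. Also $\Psi_k^2=1-(x_k-x_{k+1})^{-2}-(x_k+x_{k+1})^{-2}$. It follows that $\Psi_kE_T=0$ unless $s_kT$ exists. If it does, and $B,B'$ are the boxes at steps $k,k+1$, then $\Psi_k^2$ acts on $E_T$ by the non-zero scalar
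\begin{equation}\label{eq:Q}
Q(B,B')=\bigl(1-(\kappa_k-\kappa_{k+1})^{-2}\bigr)\bigl(1-(\kappa_k+\kappa_{k+1}+2\hbar)^{-2}\bigr).
\end{equation}

\begin{lem}\label{lem:seminormal}
For each such pair choose $\beta(B,B')\in\Bbbk$, subject to $\beta(B,B')\beta(B',B)=Q(B,B')$. There is an isomorphism $fH_\Bbbk f\cong\Cl_\ell\otimes\M$ under which the $c_{(j)}f$ generate $\Cl_\ell$ and
\[
fE_T\mapsto E_{TT},\qquad y_jf\mapsto t_+\gamma_j,\qquad\Psi_kfE_T\mapsto\beta(B,B')E_{s_kT,T}.
\]
\end{lem}

\begin{proof}
Put $\sigma_kE_T=\beta(B,B')^{-1}\Psi_kE_T$. Wherever they are defined, these operators square to $1$ and satisfy the braid relations, since both sides of a braid relation interchange the same ordered pairs of boxes. By Tits' solution of the word problem, their product along a sequence of interchanges from $T'$ to $T$ depends only on $T$ and $T'$. These products are matrix units that commute with $f$. They also commute with $c_{(j)}$ and $y_j$, because wall steps are never interchanged with one another.

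We obtain a homomorphism $\Cl_\ell\otimes\M\to fH_\Bbbk f$. It is injective, since the component at each end point is simple and $fE_T\ne0$. It is surjective, since by \eqref{eq:Psi} the algebra $H_\Bbbk$ is spanned by products of these matrix units with elements of $\mathcal P$.
\end{proof}

\begin{thm}\label{thm:order}
For a suitable choice of $\beta$, this isomorphism identifies $fHf$ with $\Cl_\ell\otimes A$.
\end{thm}

\begin{proof}
We follow the cases of Lemma \ref{lem:paths}. On $e(\bi)$ define
\[
\psi_k=\begin{cases}
\Psi_kf&\text{if }i_k\ne i_{k+1},\\
\bigl(\Psi_k-(x_k-x_{k+1})^{-1}\bigr)f&\text{in case (c)},\\
s_kf&\text{in case (d)}.
\end{cases}
\]
Then $f\psi_k=\psi_k$. Also $s_kf-\psi_k\in\mathcal Pf$ by \eqref{eq:Psi}: if $i_k\neq i_{k+1}$, then $x_k^2-x_{k+1}^2$ is a unit on $e(\bi)$, and in case (c) the element $x_k+x_{k+1}$ is a unit on $fe(\bi)$.

Let $H'\subseteq fHf$ be generated by $f\mathcal Pf$ and the $\psi_k$. The space $\mathcal Pf$ is spanned by products of $c$'s with $f\mathcal Pf$, and $s_k$ permutes the $c$'s. So $\mathcal PH'$ is a left ideal of $H$. It therefore equals $Hf$, and $fHf=H'$.

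The algebra $f\mathcal Pf$ is generated by $\Cl_\ell$ and (E1). It remains to choose $\beta$ so that the $\psi_k$ agree with (E2)--(E5), up to units of $f\mathcal Pf$ and summands in $f\mathcal Pf$. Put $\xi_k=i_k+X_k$, which acts as $\pm(\kappa_k+\hbar)$. Then \eqref{eq:Q} becomes
\[
Q=\bigl(1-(\xi_k-\xi_{k+1})^{-2}\bigr)\bigl(1-(\xi_k+\xi_{k+1})^{-2}\bigr).
\]

(a) Here $Q$ is an invertible power series in $X_k,X_{k+1}$ that depends only on the residues. Take $\beta=1$ if $i_k<i_{k+1}$, and $\beta=Q$ otherwise. Then $\psi_k$ is (E2) times a unit.

(b) If no interchange is possible, then $\psi_k=0$. Otherwise, let $X$ be the dot at the step of larger residue. When $s_kT$ exists, the other dot acts as $-X$, and so
\[
Q=\bigl(1-(1+2X)^{-2}\bigr)\bigl(1-(i_k+i_{k+1})^{-2}\bigr)=X\,U(X),\qquad U(0)\ne0 .
\]
By Lemma \ref{lem:paths}, $X=\pm t_\chi^2$ with a sign that depends only on $\bi$ and $k$. Take $\beta=t_\chi$ if $i_k<i_{k+1}$, and $\beta=\pm t_\chi U(X)$ otherwise. This is allowed because $\chi$ depends only on the boxes. Then $\psi_k$ is (E3) times a unit.

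(c) Put $i=i_k$. We have $X_k=-X_{k+1}=\varsigma t_{\chi}^2$, where $\chi$ is the colour of the small circle. By Lemma \ref{lem:paths}, the sign $\varsigma$ is determined by $(\bi,k)$, and it is also determined by $\{B,B'\}$. On $f$ we have $(x_k-x_{k+1})^{-1}=u/X_k$ and $Q=-w^2/\hbar^2$, where
\[
u=\frac{\hbar}{\varphi_i(\hbar)-\varphi_i(-\hbar)},\qquad w^2=\frac14\Bigl(1-\frac1{4i^2}\Bigr)(1-4\hbar^2).
\]
Both $u$ and $w$ are invertible power series in $\hbar^2$, and $u(0)^2=w(0)^2$. Choose $w(0)=u(0)$, and take $\beta(B,B')=\beta(B',B)=-\varsigma w/(t_+t_-)$. Then
\[
\psi_k=-\varsigma w\,\partial+\hbar^{-2}(w-u)X_k,\qquad\text{with }\hbar^{-2}(w-u)\in R.
\]

(d) Here $\Psi_k$ vanishes, and $x_k^2-x_{k+1}^2=2X_k=\pm2\hbar$. So \eqref{eq:Psi} gives
\[
s_k=-(c_k-c_{k+1})(c_kx_k-c_{k+1}x_{k+1})(2X_k)^{-1}.
\]
The factor $c_k-c_{k+1}$ is a unit. The remaining factor is a non-zero constant multiple of $\eta$, modulo $Ry_j+Ry_{j+1}$.
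\end{proof}

\section{The main theorem}

By Proposition \ref{prop:fft} and Theorem \ref{thm:order}, the projective modules $N_\bi=fe(\bi)N$ satisfy
\begin{equation}\label{eq:hom}
\Hom(N_\bj,N_\bi)=\mathcal C\otimes e(\bi)Ae(\bj).
\end{equation}
Here $\mathcal C$ is a Clifford superalgebra whose number of generators is congruent to $n+\ell\equiv|\Theta|$ modulo $2$.

\begin{prop}\label{prop:equal}
Let $\bj=\bi_b$ be as in Lemma \ref{lem:special}. Then $e(\bi)Ae(\bj)=M(\bi,\bj)$ for every $\bi$.
\end{prop}

\begin{proof}
Propositions \ref{prop:module} and \ref{prop:reduce}(1) give $e(\bi)Ae(\bj)\subseteq M(\bi,\bj)$. By Lemma \ref{lem:seminormal} and Theorem \ref{thm:order}, both sides are free over $R$ of the same rank. If they differ, there is $u\in M(\bi,\bj)$ with $u\notin A$ and $\hbar u\in A$. Then $\hbar u:N_\bj\to N_\bi$ is non-zero modulo $\hbar$. By Lemma \ref{lem:frob}, there is $g:N_\bi\to N_\bj$ such that $g\cdot\hbar u$ is non-zero modulo $\hbar$. However, Propositions \ref{prop:module} and \ref{prop:reduce}(1) show that
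\[
gu\in\mathcal C\otimes M(\bj,\bj)\subseteq\End N_\bj .
\]
This is a contradiction.
\end{proof}

\begin{thm}\label{thm:main}
The spaces $\K_r^\epsilon$ and $\K_r^\times$ are closed under multiplication. Let $\Theta$ be a core, define $(r,\epsilon)$ by \eqref{eq:type}, and let $\delta\in\{0,1\}$ be the parity of $|\Theta|$. Put $\K=\K_r^\epsilon$ for integer weights and $\K=\K_r^\times$ for half-integer weights.

Then $\tF_\Theta$ is equivalent, as a supercategory, to the category of finite-dimensional locally unital right modules over $\Cl_\delta\otimes\K$. The equivalence takes $L(\la)$ to the irreducible module supported at $\underline\la$. It takes $\F_\Theta$ to the modules over $\Cl_\delta\otimes\K/\hbar\K$.

Every remaining block of $\tF$ has a single irreducible module up to parity. It is described in the same way by $\K=R$, with $\delta$ the parity of $n$.
\end{thm}

\begin{proof}
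Let $\mathcal S$ be a finite set of diagrams $\underline\la$, and choose $m$, $\bi_a$ and $e_a$ as in Proposition \ref{prop:reduce}. Let $P_a$ be the summand of $N_{\bi_a}$ cut out by $e_a$ and a fixed primitive even idempotent of $\mathcal C$. After suitable parity shifts of the $P_a$, equation \eqref{eq:hom} and Propositions \ref{prop:equal} and \ref{prop:reduce}(2) give identifications
\begin{equation}\label{eq:iso}
\Hom(P_b,P_a)=\Cl_\delta\otimes\K(a,b)\qquad(a,b\in\mathcal S)
\end{equation}
that are compatible with products. Every type $(r,\epsilon)$ occurs for some $n$ and $\Theta$, so this proves the first assertion.

Since $\K(a,a)$ is local, $P_a=\widehat P(\la)$ for some $\la$. By Proposition \ref{prop:reduce}(2), the constituents of $P_a\otimes_R\Bbbk$ are the $L(\mu+\hbar)$ with $\mu$ compatible with $a$. By \eqref{eq:brauer} and Proposition \ref{prop:char}, the weight $\la$ has core $\Theta$, and $\underline\la$ has the same compatible states as $a$. Hence $\underline\la=a$.

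Now exhaust the diagrams by finite sets $\mathcal S_1\subseteq\mathcal S_2\subseteq\cdots$. By a diagonal argument, we may choose the parity of each $P_a$ independently of the set. Let $I_k$ be the set of even $R$-linear multiplicative identifications \eqref{eq:iso} for $\mathcal S_k$, taken modulo $\hbar^k$. It is a non-empty torsor under a linear algebraic group. The images in $I_k$ of $I_{k+1},I_{k+2},\dots$ form a descending chain of cosets of closed subgroups, so the chain stabilizes. Thus $\varprojlim I_k$ is non-empty, and \eqref{eq:iso} holds for all $a,b$ simultaneously.

For each $k$, the modules $P_a/\hbar^kP_a$ are finite-dimensional projective generators for the objects of $\tF_\Theta$ killed by $\hbar^k$. So $\bigoplus_a\Hom(P_a,-)$ is the required equivalence.

Finally, if $\la$ has entries outside $\hf\Z$, then it is strongly typical. So $\widehat P(\la)$ reduces to $L(\la)$, and its endomorphism algebra is $\Cl_\delta\otimes R$.
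\end{proof}

\begin{rem}
For $\K_1^0$, let $a$ be the diagram with two wall strands and let $b$ have the cup $(1,2)$, with dot $X$. Up to non-zero scalars,
\[
g_{ab}g_{ba}=y_1-y_2,\qquad g_{ba}g_{ab}=0,\qquad g_{ba}y_1g_{ab}=X+\hbar .
\]
At $\hbar=0$ these agree with the relations for the principal block of $\q(2)$ in \cite{MM}.
\end{rem}

\section{Serre quotients and extensions}

Write $\tF_\Z$ and $\tF_{\frac12+\Z}$ for the integer and half-integer parts of $\tF$. Let $\tF^{\,0}_\Z$ be the Serre subcategory of $\tF_\Z$ generated by the $L(\la)$ with $z(\la)>0$.

\begin{cor}\label{cor:quot}
There is an equivalence $\tF_\Z/\tF_\Z^{\,0}\simeq\tF_{\frac12+\Z}$ that takes $L(\la^\sharp)$ to $L(\la)$. The same holds with $\F$ in place of $\tF$.
\end{cor}

\begin{proof}
Integer blocks with $\epsilon=1$ lie in $\tF_\Z^{\,0}$. The map $\sharp$ matches the half-integer cores with the integer cores having $\epsilon=0$. It preserves $r$, $\delta$ and cup diagrams. On such an integer block, the quotient functor is truncation to the idempotents $1_a$ with $z(a)=0$. This truncation of $\K_r^0$ is $\K_r^\times$, by definition.
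\end{proof}

On Grothendieck groups, the quotient functor induces the projection used in \cite[Theorem 6.4]{CK}.

We turn to extensions in $\F$. Give $t_\pm$ degree $2$, and shift the degrees in $\K(a,b)$ by the number of cups of $a$ minus the number of cups of $b$. The basis \eqref{eq:K} is then homogeneous, and $\K/\hbar\K$ is a graded algebra. The $y_j$ have degree $2$ and the dots have degree $4$. Call the cups and caps of $a\bar b$ its \emph{arcs}. Then $\deg g_{ab}$ is a sum over components: a circle with $k$ arcs contributes $k-2$, and a line with $k$ arcs contributes $k$. In particular, the grading is non-negative, and its degree zero part is spanned by the $1_a$.

Call $(a,b)$ \emph{elementary} if $a\bar b$ has a colouring, exactly one component contributes to $\deg g_{ab}$, and this component is of one of the following kinds:
\begin{itemize}
\item[(i)] a wall line with one arc;
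\item[(ii)] a circle with four arcs;
\item[(iii)] a ray line with two arcs;
\item[(iv)] a wall line with two arcs.
\end{itemize}

\begin{thm}\label{thm:ext}
Let $\la,\nu$ be integer or half-integer dominant weights with the same core. Then $\Ext^1_\F(L(\la),L(\nu))$ has dimension $\dim\End_\g L(\nu)$ in the following two cases:
\begin{itemize}
\item[(1)] $\la=\nu$ and $z(\la)>0$;
\item[(2)] $(\underline\la,\underline\nu)$ is elementary of kind {\rm(i)}, {\rm(ii)} or {\rm(iii)}.
\end{itemize}
In all other cases it is zero.
\end{thm}

\begin{proof}
By Theorem \ref{thm:main} we must compute $J/J^2$, where $J$ is the part of $\K/\hbar\K$ of positive degree. For an elementary pair of kind (ii), (iii) or (iv), the vector $\omega_{\pi(a,b)}$ is a scalar. For kind (i), suppose that $a'$ comes from $a$ by closing the wall strands $j,j+1$ into a cup, and put $\eta_j=\gamma_j-\gamma_{j+1}$. The defining equations show that
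\begin{equation}\label{eq:cupcap}
\begin{gathered}
\omega_{\pi(a,a')}\text{ is injective with image }\ker\eta_j,\\
\omega_{\pi(a',a)}\text{ is surjective with kernel }\ker\eta_j .
\end{gathered}
\end{equation}

We first show that $J$ is generated by the $y_j$ and the elementary $g_{ab}$. Let $a\ne b$, and suppose that $a\bar b$ has a colouring. Suppose $b$ has a cup that is not in $a$; the opposite case is symmetric. Choose such a cup $(p,q)$ so that all cups inside it belong to $a$. By Lemma \ref{lem:lines}, the points $p,q$ do not carry two rays of $a$, nor a ray and a wall strand. A saddle move on $a$ at $p,q$ therefore gives a cup diagram $a'$ containing the cup $(p,q)$; if both points carry wall strands, we discard the resulting wall arc.

The pair $(a,a')$ is elementary, and $a'\bar b$ has one more circle than $a\bar b$. So $\deg g_{ab}=\deg g_{aa'}+\deg g_{a'b}$. Every state compatible with $a$ and $b$ is compatible with $a'$, and $\omega_{\pi(a,a')}$ is injective. Hence $g_{aa'}g_{a'b}\ne0$ in $\K$, and by its degree this product is a constant multiple of $g_{ab}$. By induction, every $g_{ab}$ is a multiple of a product of elementary ones.

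The other basis elements are obtained by multiplying $g_{ab}$ by dots and by the $y_j$. Given a cup $u$ of $a$, let $u'$ be the cup immediately enclosing it. If there is none, let $u'$ be the first wall strand or ray to its right. The saddle move on $u$ and $u'$ gives an elementary pair $(a,a')$, with $g_{aa'}g_{a'a}$ a non-zero multiple of $(\chi(u)+\chi(u'))\hbar$. By induction on the nesting, all dots lie in $J^2$. This proves the claim.

The generators of kind (i) have degree $1$, and all the others have degree $2$. It remains to examine products of two generators of kind (i). Each of these adds or removes one cup and leaves the rays unchanged. So no generator of kind (ii) or (iii) is such a product. A generator of kind (iv) is such a product, through the diagram in which the three points on its line all carry wall strands. Indeed, this product is non-zero by \eqref{eq:cupcap}, because $\eta_j\eta_{j+1}+\eta_{j+1}\eta_j$ is a non-zero scalar and hence $\ker\eta_j\cap\ker\eta_{j+1}=0$.

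Finally, consider $g_{aa'}g_{a'a}$ of kind (i). By \eqref{eq:cupcap}, it is zero if $a'$ has more wall strands than $a$, and it is a non-zero multiple of $y_j-y_{j+1}$ if $a'$ closes the strands $j,j+1$. Every $j<z(a)$ occurs. So when $z(a)>0$, the $y_j$ span a one-dimensional subspace of $J/J^2$.
\end{proof}

Case (1) recovers \cite[Theorem 3.1]{GS}. Case (2) completes the criterion of \cite[Theorem A]{Go} for integer weights.

\end{document}
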